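# A short proof that CH₀ = ℤ for rationally connected varieties over k((t))

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $k$ be an algebraically closed field of characteristic $0$. We prove directly that the degree map $CH_0(X)\to\mathbb Z$ is an isomorphism for every smooth projective rationally connected variety $X$ over $k((t))$. The proof does not use the minimal model program, Kato homology, or any case of the integral Hodge or Tate conjecture. Its main step is one dimension count followed by Bertini's connectedness theorem.

## 1. Introduction

Throughout, $k$ is algebraically closed of characteristic $0$, and "rationally connected" means geometrically rationally connected. We write $A_0(X)$ for the kernel of $\deg\colon CH_0(X)\to \mathbb Z$.

**Theorem 1.** *Let $X$ be a smooth projective rationally connected variety over $k((t))$. Then $\deg\colon CH_0(X)\to\mathbb Z$ is an isomorphism.*

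We deduce this from a global statement.

**Theorem 2.** *Let $F=k(B)$ be the function field of a smooth projective curve $B$, and let $X$ be a smooth projective rationally connected variety over $F$. Then any two points of $X(F)$ have the same class in $CH_0(X)$.*

### Previous results

Colliot-Thélène [CT83] proved Theorem 1 for surfaces, and Pirutka [Pi] proved it for rationally simply connected varieties. Tian [Ti, Theorem 1.1] proved it under any one of three hypotheses:

1. $\dim X\le 3$;
2. the integral Hodge/Tate conjecture, with finite coefficients, holds for one-cycles on smooth projective rationally connected $k$-varieties of dimension at most $\dim X$;
3. the Tate conjecture holds for surfaces over finite fields.

Tian uses a theorem of Saito and Sato [SS] to pass to the special fibre of a model. He then follows its Kato homology through the minimal model program, by a simultaneous induction on klt singularities, fibrations and degenerations. This reduces the problem to hypothesis 2, which theorems of Voisin supply in cases 1 and 3.

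The recent preprint [A] proves the integral Hodge conjecture for one-cycles on rationally connected varieties; see also [B] and [C]. It obtains Theorem 1 unconditionally by combining that result with Tian's theorem [A, Corollary 1.4]. For $k=\mathbb C$, Theorem 2 appears in [D, Lemma 27]. The proof there uses the equality of homological and algebraic equivalence for one-cycles on rationally connected varieties. I have seen these four preprints only in excerpts, and nothing below depends on them.

### What is new

The contribution is the proof. It gives Tian's theorem with none of its three hypotheses. It replaces both halves of the known argument, the minimal model induction and the integral Hodge conjecture, by the elementary construction of §§2–3.

The idea is to join the two sections of a model over $B$ by vertical rational curves, forming a ladder. We view the ladder as a curve of degree two over $B$ in $B\times\mathbb P^1$. Its map to the model deforms over a subvariety of the linear system whose codimension is bounded *independently of the number of rungs*. With enough rungs, Bertini's theorem gives a connected family in which the two rails change places. Following one rail takes us from the first section to the second.

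The ladder is a variant of the combs of Kollár, Miyaoka and Mori [KMM]. Moving a cover of $B$ together with its map to the model is an idea of Graber, Harris and Starr [GHS]. The passage to $k((t))$ in §§4–5 follows known lines. It uses approximation, as in [Ti], and a form of the Saito–Sato theorem, which we prove by the method of Bloch's appendix to [EW].

### Standard facts

Besides resolution of singularities and basic intersection theory and étale cohomology, we use the following.

**Fact 1** ([KMM], [Ko, IV.3.9–3.11]). In characteristic $0$, rational connectedness is an open condition in smooth projective families. Any two distinct points of a smooth projective rationally connected $k$-variety $Y$ are the images of $0$ and $\infty$ under a map $\varphi\colon\mathbb P^1\to Y$ with $\varphi^*T_Y$ ample.

**Fact 2** (Mori's dimension estimate; [Ko, I.2.14–2.15], applied to the image of a section). Let $\mathcal D\to P$ be a flat projective family of curves over a smooth $k$-variety, and let $\mathcal Y\to\mathcal D$ be smooth and quasi-projective. Let $H$ be the scheme of pairs $(g,f)$, where $g\in P$ and $f$ is a section of $\mathcal Y$ over the fibre $D_g$. Put $\mathcal N=f^*T_{\mathcal Y/\mathcal D}$. At $(g,f)$, the fibre of $H\to P$ has tangent space $H^0(\mathcal N)$, and $H$ has dimension at least $\dim P+h^0(\mathcal N)-h^1(\mathcal N)$.

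**Fact 3** (Bertini; [FL, Theorems 1.1 and 2.1]). Let $M$ be an irreducible $k$-variety, $q\colon M\to\mathbb P^r$ a morphism, and $\Lambda$ a linear subspace of codimension $s<\dim q(M)$. For general $\Lambda$, the preimage $q^{-1}(\Lambda)$ is irreducible of codimension $s$. If $M$ is projective, the preimage is nonempty and connected for *every* $\Lambda$.

**Fact 4** (decomposition of the diagonal; [BS], [CT05, Proposition 11]). If $X$ is smooth, projective and rationally connected over a field, then $A_0(X)$ is killed by a positive integer.

**Fact 5** ([GHS]). A smooth projective rationally connected variety over the function field of a $k$-curve has a rational point.

**Fact 6** ([Gr]). A solution in $k[[t]]$ of a system of polynomial equations over $k$ is congruent, modulo any given power of $t$, to a solution in power series algebraic over $k(t)$.

## 2. Families of $F$-points

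Let $F=k(B)$. Let $V$ be a reduced quasi-projective $k$-scheme and $Y$ a quasi-projective $F$-scheme. Call a map $\psi\colon V(k)\to Y(F)$ a **family** if it is induced by an $F$-morphism $U\to Y$, where $U\subset V_F$ is an open set containing $V(k)$.

A dense subset of $V(k)$ is dense in the reduced scheme $V_F$. So if the values of $\psi$ on such a subset lie in a closed subscheme $Y'\subset Y$, then $\psi$ is a family with values in $Y'$.

**Lemma 3.** *Suppose that $V$ is irreducible and $Y$ is projective. Let $\psi$ be a family, let $\mu_0\in V(k)$, and let $q\colon V\to P$ be a morphism to a projective $k$-variety. After shrinking $V$ around $\mu_0$, there is an irreducible projective variety $M$, containing $V$ as an open subset, to which $q$ extends as a morphism and $\psi$ extends as a family.*

*Proof.* Assume $V$ is affine, and embed $Y$ in $\mathbb P^r_F$. Near $\mu_0$ we have $\psi=(\psi_0:\dots:\psi_r)$, where the $\psi_i\in\mathcal O(V)\otimes_kF$ do not all vanish at $\mu_0$. Write
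$$\psi_i=\sum_j a_{ij}\,\epsilon_j,$$
with $a_{ij}\in\mathcal O(V)$ and with the $\epsilon_j\in F$ linearly independent over $k$.

After shrinking $V$, the $a_{ij}$ define a $k$-morphism $a\colon V\to\mathbb P^s_k$. Then $\psi=\lambda\circ a$, where $\lambda\colon\mathbb P^s_F\dashrightarrow\mathbb P^r_F$ is the linear projection $(u_{ij})\mapsto(\sum_j u_{ij}\epsilon_j)_i$. By linear independence, $\lambda$ is defined at every point of $\mathbb P^s(k)$.

Take a projective compactification $M$ of $V$ to which $a$ and $q$ extend, by closing up their graph. Then $\lambda\circ a$ is a family on $M$. Its values lie in $Y$ by density. ∎

**Lemma 4.** *Let $X$ be smooth, projective and rationally connected over $F$. Let $\sigma\colon\Sigma(k)\to X(F)$ be a family, with $\Sigma$ projective and connected. Then all values of $\sigma$ have the same class in $CH_0(X)$.*

*Proof.* Any two $k$-points of $\Sigma$ are joined by a chain of irreducible curves. By normalizing these, we may assume that $\Sigma$ is a smooth projective connected curve. Then $\sigma$ extends to a morphism $\Sigma_F\to X$. It induces a homomorphism
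$$\operatorname{Pic}^0(\Sigma)\to A_0(X),\qquad [a]-[b]\mapsto[\sigma(a)]-[\sigma(b)].$$
The source is divisible because $k$ is algebraically closed. The target has finite exponent by Fact 4. So the homomorphism is zero. ∎

## 3. Proof of Theorem 2

Let $x\ne y$ be points of $X(F)$. Choose a smooth projective $k$-variety $\mathcal X$ with a morphism to $B$ whose generic fibre is $X$. The points $x,y$ extend to sections $s_0,s_\infty$. As $\mathcal X$ is smooth, both sections lie in the open set $\mathcal X^\circ$ where $\mathcal X\to B$ is smooth. Put
$$\mathcal T=T_{\mathcal X^\circ/B},\qquad e=h^1(B,s_0^*\mathcal T)+h^1(B,s_\infty^*\mathcal T),\qquad m=e+1.$$

**Step 1: the ladder.** Call $b\in B(k)$ *good* if the fibre $\mathcal X_b$ is smooth and rationally connected and $s_0(b)\neq s_\infty(b)$. All but finitely many points are good.

Choose a nonconstant map $\tau\colon B\to\mathbb P^1$, and $m+1$ points of $\mathbb P^1$ over which the fibres of $\tau$ are reduced and consist of good points. Changing the coordinate, assume that $0$ and $\infty$ are among these points. Let $w_0\in k[\tau]$ be a polynomial of degree $m$ whose roots are the $m$ finite ones. Note that $\tau$ divides $w_0$.

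Let $P$ be the projective space of polynomials $g\in k[\tau,z]$ with $\deg_\tau g\le m+1$ and $\deg_z g\le2$. Each $g\in P$ defines a curve of bidegree $(m+1,2)$ in $\mathbb P^1\times\mathbb P^1$. Let $D_g\subset B\times\mathbb P^1$ be its pullback. These curves form a flat projective family $\mathcal D\to P$.

For $g_0=w_0(\tau)\,z$, the curve $D_{g_0}$ is nodal and has the shape of a ladder. Its two rails are $B\times\{0\}$ and $B\times\{\infty\}$. Its rungs are the lines $\{b\}\times\mathbb P^1$, with $b$ lying over one of the chosen points.

Define a $B$-morphism $f_0\colon D_{g_0}\to\mathcal X^\circ$ as follows. On the rails it is $s_0$ and $s_\infty$. On the rung over $b$ it is a map $\varphi_b\colon\mathbb P^1\to\mathcal X_b$ from $s_0(b)$ to $s_\infty(b)$ with $\varphi_b^*\mathcal T$ ample, given by Fact 1.

Restriction to the rails gives an exact sequence
$$0\to\bigoplus_b(\varphi_b^*\mathcal T)(-2)\to f_0^*\mathcal T\to s_0^*\mathcal T\oplus s_\infty^*\mathcal T\to0 .$$
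The left term has no $H^1$, by ampleness. Hence $h^1(f_0^*\mathcal T)=e$.

**Step 2: deforming the ladder.** Apply Fact 2 to $\mathcal Y=\mathcal D\times_B\mathcal X^\circ$. Then $H$ parametrizes pairs $(g,f)$ with $f\colon D_g\to\mathcal X^\circ$ a $B$-morphism. Let $q\colon H\to P$ be the projection, and put $\mu_0=(g_0,f_0)$ and $h=h^0(f_0^*\mathcal T)$.

There is an irreducible affine subvariety $V\subset H$ through $\mu_0$ of dimension at least $\dim P+h-e$. The fibre of $q$ has dimension at most $h$ at $\mu_0$. Therefore
$$\dim q(V)\ge\dim P-e. \tag{1}$$

Since $\tau\in F$ is transcendental over $k$, each $g\in P(k)$ is a nonzero binary quadratic form in $z$ over $F$. Its zero scheme in $\mathbb P^1_F$ is the generic fibre of $D_g\to B$. Put $W=X\times_F\mathbb P^1_F$. For $\mu=(g,f)\in V(k)$, the graph of $f$ on this generic fibre is a subscheme of $W$ of length two. Let
$$\psi(\mu)\in(\operatorname{Sym}^2W)(F)$$
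be its cycle.

The map $\psi$ is a family. Indeed, the universal graph is finite and flat of degree two over the open subset of $V_F$ where the quadratic form is nonzero, and this subset contains $V(k)$.

By Lemma 3, after shrinking $V$ around $\mu_0$, we can extend $q$ and $\psi$ to an irreducible projective variety $M\supset V$. We have
$$\psi(\mu_0)=(x,0)+(y,\infty). \tag{2}$$
Moreover, for every $\mu\in M(k)$,
$$\text{the image of }\psi(\mu)\text{ in }\operatorname{Sym}^2\mathbb P^1_F\text{ is the pair of roots of }q(\mu). \tag{3}$$
This equality of two families holds on $V$, and hence on $M$ by density.

**Step 3: exchanging the rails.** For $c\in k$ put
$$p_c=(z-c)(cz-\tau)=-c^2z+c\,(z^2+\tau)-\tau z,$$
and put $p_\infty=z$. Up to scalars, $p_c$ depends algebraically on $c\in\mathbb P^1$. Its roots in $\mathbb P^1(F)$ are $c$ and $\tau/c$. They are **distinct for every** $c\in\mathbb P^1(k)$, because $\tau$ is nonconstant.

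Consider the $m$-dimensional linear subspaces
$$\Lambda_c=\{\,w(\tau)\,p_c\ :\ 0\neq w\in k[\tau],\ \deg w\le m\,\}\subset P .$$
The ladder lies in both $\Lambda_0$ and $\Lambda_\infty$, since
$$g_0=-(w_0/\tau)\,p_0=w_0\,p_\infty .$$
Hence the closed subset
$$\Sigma=\{(c,\mu)\in\mathbb P^1\times M\ :\ q(\mu)\in\Lambda_c\},$$
which we give its reduced structure, contains $(0,\mu_0)$ and $(\infty,\mu_0)$.

By (1), we have $\operatorname{codim}\Lambda_c=\dim P-e-1<\dim q(M)$. By Fact 3, every closed fibre $q^{-1}(\Lambda_c)$ of the proper map $\Sigma\to\mathbb P^1$ is nonempty and connected. So **$\Sigma$ is connected**.

**Step 4: following one rail.** Let $(c,\mu)\in\Sigma(k)$. The factor $w(\tau)$ is a unit in $F$, so the roots of $q(\mu)$ are $c$ and $\tau/c$. By (3), the cycle $\psi(\mu)$ consists of one $F$-point over $c$ and one over $\tau/c$. Write the first as $(\sigma(c,\mu),c)$, with $\sigma(c,\mu)\in X(F)$.

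To check that $\sigma$ is a family, consider the square
$$\begin{array}{ccc}W\times W&\longrightarrow&\operatorname{Sym}^2W\\ \downarrow&&\downarrow\\ \mathbb P^1\times\mathbb P^1&\longrightarrow&\operatorname{Sym}^2\mathbb P^1 .\end{array}$$
It is cartesian over the locus of pairs of distinct points of $\mathbb P^1$, because both rows are $\mathbb Z/2$-torsors there. The map $(c,\mu)\mapsto\big(\psi(\mu),(c,\tau/c)\big)$ is a family with values in this part of the fibre product. So it is a family with values in $W\times W$, and $\sigma$ is its projection to the first copy of $X$.

By (2), $\sigma(0,\mu_0)=x$ and $\sigma(\infty,\mu_0)=y$. Lemma 4 gives $[x]=[y]$. ∎

## 4. A divisibility lemma

From now on $R=k[[t]]$ and $K=k((t))$. A *regular model* is a regular integral scheme $\mathcal X$, flat and projective over $R$. Let $X$ be its generic fibre, and let $E_i$ be the reduced irreducible components of its special fibre $\mathcal X_k$.

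An integral closed curve $Z\subset\mathcal X$ is either *vertical* (contained in $\mathcal X_k$) or *horizontal* (finite and flat over $R$). The intersection number $Z\cdot E_i$ is $\deg\mathcal O(E_i)|_Z$ in the first case and $\operatorname{length}(Z\cap E_i)$ in the second. These numbers respect rational equivalence and satisfy the projection formula [Fu, Chapter 2 and §20.1].

The next lemma is known ([SS]; Bloch's appendix to [EW]). It does not involve rational connectedness.

**Lemma 5.** *Let $\zeta$ be a one-cycle on a regular model with $\zeta\cdot E_i=0$ for all $i$. Then $\zeta|_X$ is divisible in $CH_0(X)$ by every integer $N\geq1$.*

*Proof.* **A surface containing $\zeta$.** Embed the disjoint union of the normalizations of the components of $\zeta$ in some $\mathbb P^a_R$ with $a\ge 2$, and hence in $\mathcal X\times_R\mathbb P^a_R$. The lifted cycle satisfies the hypothesis by the projection formula, and the conclusion for it pushes forward to $X$. So we may assume that the support $Z$ of $\zeta$ is regular and that $n=\dim\mathcal X\ge3$.

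Let $\mathcal I$ be the ideal of $Z$. Fix a very ample $\mathcal O(1)$, and choose $l$ such that $\mathcal I(l-1)$ is globally generated. Let $S$ be the zero scheme of $n-2$ sections of $\mathcal I(l)$ whose classes in $H^0(\mathcal I(l))\otimes_Rk$ are general. It has two properties.

(a) *$S$ is regular of dimension two along $Z$.* At a closed point $p\in Z$, the space $\mathcal I\otimes k(p)$ has dimension $n-1$ and injects into $\mathfrak m_p/\mathfrak m_p^2$. Linear dependence of $n-2$ vectors in it is a condition of codimension two, while $p$ varies in dimension at most one. So general sections are independent at every such $p$.

(b) *Each $S\cap(E_i\setminus Z)$ is an irreducible curve.* This follows from Fact 3, since the sections of $\mathcal I(l)$ embed $E_i\setminus Z$ in projective space.

By (b), the special fibre $S_k$ has dimension one. So the $n-2$ equations together with $t$ form a regular sequence, and $S$ is a Cohen–Macaulay surface, flat over $R$. By (a), $\zeta$ is a Cartier divisor on $S$.

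**Making $\zeta$ horizontal.** Write $\mathcal O_S(\zeta)$ as a difference of two very ample line bundles. Choose a section of each that vanishes at no generic point of $S_k$. This shows that $\zeta$ is rationally equivalent to a horizontal cycle. Replace $\zeta$ by that cycle and repeat the construction of $S$. We may thus assume that $Z$ is horizontal.

**Extracting a root.** Now $Z\cap E_i$ is finite. The scheme $S\cap E_i$ is cut out of $E_i$ by $n-2$ equations, so it has no isolated points. By (b) it is therefore irreducible. The degree of $\mathcal O_S(\zeta)$ on $S\cap E_i$ is $\zeta\cdot E_i=0$. Hence $\mathcal O_S(\zeta)$ has degree zero on every irreducible component of $S_k$.

The Kummer sequence and proper base change give an injection
$$\operatorname{Pic}(S)/N\hookrightarrow H^2(S,\mu_N)=H^2(S_k,\mu_N)=\bigoplus\mathbb Z/N,$$
which records the degrees on the reduced components of $S_k$. So $\mathcal O_S(\zeta)\cong L^{\otimes N}$ for some line bundle $L$. Then $\zeta|_X$ is $N$ times the image of $c_1(L)\cap[S_K]$ in $CH_0(X)$. ∎

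## 5. Proof of Theorem 1

By resolution of singularities, $X$ has a regular model $\mathcal X$.

**Step 1: approximation.** Fix a finite, possibly empty, set of sections of $\mathcal X$. We claim that there is a regular model $\mathcal X'$, with corresponding sections, such that:

- $\mathcal X'$ and its sections agree with $\mathcal X$ and its sections modulo $t^2$;
- the generic fibre of $\mathcal X'$ and its marked points come from a smooth projective rationally connected variety over a subfield $F\subset K$ finite over $k(t)$.

Indeed, $\mathcal X$ and its sections descend to a flat projective scheme $\mathcal X_A$, with sections, over a finitely generated $k$-subalgebra $A\subset R$. By Fact 1, there is a nonzero $\delta\in A$ such that the fibres over $A[1/\delta]$ are smooth and rationally connected.

Choose $r\ge2$ with $r>\operatorname{ord}_t\delta$. By Fact 6, there is a $k$-algebra map $\rho\colon A\to R$ that is congruent to the inclusion modulo $t^r$ and whose image is algebraic over $k(t)$. In particular $\rho(\delta)\ne0$. Take $\mathcal X'=\mathcal X_A\otimes_{A,\rho}R$ and $F=\operatorname{Frac}(\rho(A)[t])$.

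It remains to check that $\mathcal X'$ is regular. The schemes $\mathcal X$ and $\mathcal X'$ are flat and projective over $R$ and agree modulo $t^2$. So their local rings at closed points have the same dimensions and the same cotangent spaces. Since $\mathcal X$ is regular, so is $\mathcal X'$.

**Step 2: $X(K)$ is nonempty.** Apply Step 1 with no sections. By Fact 5, $\mathcal X'$ has a section. At its closed point $p$ we have $t\notin\mathfrak m_p^2$, so the common special fibre is smooth at $p$. Hensel's lemma lifts $p$ to a section of $\mathcal X$.

**Step 3: any two points $x,y\in X(K)$ are rationally equivalent.** Apply Step 1 to their closures $\bar x,\bar y$, obtaining sections $\bar x',\bar y'$ of $\mathcal X'$. By Theorem 2, the cycle $\bar x'-\bar y'$ is rationally trivial on the generic fibre. By the localization sequence, it is rationally equivalent on $\mathcal X'$ to a one-cycle $\Gamma$ supported on $\mathcal X'_k=\mathcal X_k$. Thus
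$$(\bar x'-\bar y'-\Gamma)\cdot E_i=0\quad\text{on }\mathcal X',\text{ for all }i.$$

These intersection numbers depend only on the data modulo $t^2$:

- A section has intersection number $1$ with the whole special fibre. So its intersection number with $E_i$ is $1$ if its closed point lies on $E_i$, and $0$ otherwise.
- If $\mathcal J$ is the ideal of $E_i$, then $\mathcal O(-E_i)|_{\mathcal X_k}=\mathcal J/t\mathcal J$. This sheaf is determined modulo $t^2$, because $t^2\in t\mathcal J$. Hence so is $\Gamma\cdot E_i$.

Therefore $(\bar x-\bar y-\Gamma)\cdot E_i=0$ on $\mathcal X$ for all $i$. By Fact 4, choose $N\ge 1$ that kills $A_0(X)$. Lemma 5 gives $[x]-[y]=N\alpha$ for some $\alpha\in CH_0(X)$. Then $\alpha$ has degree zero, so $[x]=[y]$.

**Step 4: conclusion.** Fix $x\in X(K)$, and let $p$ be a closed point of $X$ of degree $d$. Its residue field is $K'\cong k((t^{1/d}))$, which is again a Laurent series field over $k$. Both $p$ and $x$ give $K'$-points of $X_{K'}$. These are rationally equivalent by Step 3, applied over $K'$. Pushing forward to $X$ gives $[p]=d\,[x]$.

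Hence $CH_0(X)$ is generated by the class $[x]$ of degree one, and the degree map is an isomorphism. ∎

The argument of Step 4, with Theorem 2 and Fact 5, also gives $CH_0(X)\cong\mathbb Z$ over the function field of any $k$-curve.
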